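\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\newcommand{\R}{\mathbf R}
\newcommand{\N}{\mathbf N}
\newcommand{\T}{\mathbf T}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bC}{\mathbf C}
\newcommand{\eps}{\epsilon}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Classification of purely infinite free products]{A classification theorem for purely infinite, simple $C^*$-algebras arising from free products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L35, 46L09, 46L36, 46L54}

\begin{abstract}
Let $D$ be the free Araki--Woods $C^*$-algebra with countable Lebesgue spectrum. Let $C$ be unital, separable and nuclear, with a state that is faithful on its weak closure. The reduced free product $C*D$ is purely infinite, simple and not nuclear, and we show that it is classified by the $KK$-class of $C$ with its unit, whatever the state. To this end we prove that the factor $D''$ freely absorbs every injective von Neumann algebra, and we give conditions under which $KK$-equivalent purely infinite, simple $C^*$-algebras that are dense in the same factor are isomorphic.
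\end{abstract}

\maketitle

Reduced free products of $C^*$-algebras go back to Voiculescu \cite{V} and Avitzour \cite{Av}. From unital $C^*$-algebras $A_1,A_2$ and states $\phi_1,\phi_2$ with faithful GNS representations, one obtains a pair
\[ (A,\phi)=(A_1,\phi_1)*(A_2,\phi_2) \]
in which $A_1$ and $A_2$ are free (see \cite{VDN}). When one of the states is not a trace, $A$ is very often purely infinite and simple. Dykema and R\o rdam proved this for certain products involving a nonfaithful state \cite{DR1}, and for products of infinitely many algebras \cite{DR2}. Choda and Dykema \cite{CD} proved it when $A_1$ is a reduced crossed product by an infinite group, with a compatible state. By \cite{FKOP} and \cite{Go}, it also holds under Avitzour's condition.

One would like to know which algebras these are. Separable, nuclear, purely infinite, simple $C^*$-algebras are classified by $KK$-theory, by the theorem of Kirchberg and Phillips (see \cite{Ph}, \cite{Ro}, \cite{Ga}). But a reduced free product is seldom nuclear, and its construction depends on the states.

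For traces, a classification has recently emerged. Hirshberg and Phillips \cite{HP} proved that the infinite free power of $C([0,1])$ absorbs certain nuclear free factors. Adapting the proof in \cite{OAI} that the free group factors are isomorphic, Shlyakhtenko \cite{Sh4} identified the $C^*$-algebras of all free semicircular systems with at least two elements. Elliott, Li and Niu \cite{ELN} then classified tracial free products of nuclear UCT algebras with that infinite free power. As is pointed out in \cite{HP}, the purely infinite case is different: there is no distinguished state, and inner automorphisms move the given one. The type III von Neumann algebras are also less well understood. Dykema \cite{Dy} showed that $L(F_\infty)$ freely absorbs every hyperfinite tracial algebra. By contrast, many isomorphism questions for free Araki--Woods factors \cite{Sh1} that are not almost periodic were left open in \cite{HSV}.

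Here we obtain a classification in the purely infinite case that needs no periodicity or invariance of the state. Let $D$ be the free Araki--Woods $C^*$-algebra of the regular representation $\lambda$ of $\R$, taken with infinite multiplicity. We show that the algebras $(C,\phi)*D$, with $C$ nuclear, are classified by the same invariant as in the Kirchberg--Phillips theorem. Thus $\phi$ is forgotten, and so is the von Neumann algebra that it generates. For example, the free products of $D$ with $C([0,1])$, with the Jiang--Su algebra and with $\mathcal O_\infty$ are all isomorphic to $D$. The theorem applies to the algebras of \cite{CD} when $A_1$ is separable and nuclear, its state is separating in the sense below, and $A_2=D$. It also shows that $\lambda^{\oplus\infty}$ and $1\oplus\lambda^{\oplus\infty}$ give isomorphic free Araki--Woods factors, although their free quasi-free states have different centralizers. So the nonzero eigenvalue required in \cite[Theorem A]{HSV} cannot be dispensed with.

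The passage from von Neumann algebras to $C^*$-algebras is made by Theorem~2, which does not involve free products. The idea of lifting maps from a von Neumann algebra comes from Schafhauser \cite{Sc} and \cite{CGSTW}; in our case that algebra is of type III and is not injective. In place of nuclearity we use a condition on small corners, related to the Akemann--Ostrand property \cite{AO}. We verify it by combining a counting argument, concentration of measure and strong convergence, a method due to Hayes \cite{Ha}. We have not verified this condition for general nontracial free products, so we do not classify them all. Nor do we treat faithful states that fail to be separating.

\begin{notation}
Tensor products of $C^*$-algebras are minimal, and $\odot$ is the algebraic tensor product. A completely positive (c.p.) map is \emph{factorable} if it factors through a matrix algebra by c.p.\ maps. We write $\iota:A\to A_\omega$ for the inclusion into the norm ultrapower along a free ultrafilter on a countable set. The usual diagonal argument, which turns countably many approximate conditions in $A_\omega$ into exact ones, is used freely. Apart from biduals, ultrapowers and commutants in arbitrary representations, von Neumann algebras have separable predual.

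A faithful state $\phi$ on $C$ is \emph{separating} if it extends to a faithful normal state on $\pi_\phi(C)''$. Faithful traces and faithful KMS states are separating, and every unital separable $C^*$-algebra has a separating state.

Let $L=L^2(\R)\otimes\ell^2$ and $\mathcal K=L\oplus\overline L$. For $h\in C_c(\R)$ put $\tilde h(a)=e^{a/2}h(a)$, and on the full Fock space over $\mathcal K$ consider the operators
\[ w(h,j)=\ell(h\otimes\delta_j)+\ell\big(\overline{\tilde h\otimes\delta_j}\big)^*,\qquad j\in\N, \]
where $\ell$ denotes left creation. Then $D$ is the unital $C^*$-algebra that they generate, and $\varphi$ is the vacuum state. By \cite{Sh1}, $\varphi$ is separating, its modular group multiplies $h(a)$ by $e^{ita}$, and $D''$ is a noninjective factor of type III$_1$. Splitting the set of indices $j$ shows that $(D,\varphi)$ is the free product of infinitely many copies of itself. Free product states are also denoted by $\varphi$.

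Let $M$ be a type III factor in standard form. A \emph{tuple} is a finite sequence of self-adjoint elements. For tuples $\ba=(a_i)$ and $\bb=(b_i)$ in $M$, let $d(\ba,\bb)$ be the least $\eps\ge0$ such that, for all self-adjoint contractions $c_i\in M'$,
\[ \sum a_i\otimes c_i\ge0\ \text{ in }M\otimes M'\quad\Longrightarrow\quad\sum b_ic_i\ge-\eps\ \text{ on }L^2(M). \]
Clearly $d(\ba,\cdot)$ is subadditive, $d(\ba,\bb)\le\sum\|b_i\|$, and $d(\ba,y^*\bb y)\le\|y\|^2d(\ba,\bb)$ for $y\in M$. If $\beta$ is a c.p.\ map into $M$ from an operator system containing $\ba$, then
\begin{equation}\label{mono}
d(\ba,\bb)\le d(\beta(\ba),\bb),
\end{equation}
and $d(\ba,\beta(\ba))=0$ if $\beta$ is factorable.

We call a weakly dense unital $C^*$-subalgebra $A\subseteq M$ \emph{tight} if the following hold.
\begin{itemize}
\item[(T1)] For every representation $\pi$ of $A$ disjoint from the one on $L^2(M)$, the product map on $A\odot\pi(A)'$ is continuous for the minimal norm.
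\item[(T2)] $d(\ba,x_n^*\ba x_n)\to0$ for every tuple $\ba$ in $A$ and every bounded sequence $x_n$ in $M$ that tends $*$-strongly to $0$.
\end{itemize}
Informally, $A$ is nuclear outside $M$ and nearly nuclear in small corners of $M$.
\end{notation}

\begin{theorem}
\begin{itemize}
\item[(i)] Let $P$ be an injective von Neumann algebra with a faithful normal state $\phi$. Then the von Neumann algebra free product $(P,\phi)*(D'',\varphi)$ is isomorphic to $D''$.
\item[(ii)] For $k=1,2$, let $C_k$ be a unital, separable, nuclear $C^*$-algebra with a separating state $\phi_k$, and let
\[ B_k=(C_k,\phi_k)*(D,\varphi) \]
be the reduced free product. Then $B_k$ is purely infinite, simple, exact and not nuclear. Moreover, $B_1\cong B_2$ if and only if there is an invertible element of $KK(C_1,C_2)$ that carries $[1]$ to $[1]$.
\end{itemize}
In particular, if $C_1$ and $C_2$ satisfy the UCT, then $(K_0(C_k),[1],K_1(C_k))$ is a complete invariant for $B_k$.
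\end{theorem}

\begin{theorem}
Let $A$ and $B$ be tight subalgebras of the same type III factor $M$. Suppose that each is separable, exact, purely infinite, simple and $KK$-equivalent to a separable nuclear $C^*$-algebra. If $\kappa\in KK(A,B)$ is invertible and $\kappa_*[1]=[1]$, then there is an isomorphism $A\to B$ that induces $\kappa_*$ on $K$-theory.
\end{theorem}

\begin{proof}[Proof of Theorem 2]
The plan is to approximate $A$ strongly by elements of $B$. The resulting map fails to be multiplicative only in a small corner, where tightness makes it nuclear. We cut that corner off with a projection, apply Kirchberg's theorems inside it, and finish by intertwining.

We need two known facts about a unital, purely infinite, simple $C^*$-algebra $B_0$.
\begin{itemize}
\item[(K1)] If $F\subseteq B_0$ is a separable unital subalgebra and $V:F\to B_0$ is nuclear and c.p., then there is a bounded sequence $x_n$ in $B_0$ with $x_n^*yx_n\to V(y)$ for all $y\in F$.
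\item[(K2)] Let $A_0$ be unital, separable, exact and $KK$-equivalent to a separable nuclear algebra. Every element of $KK(A_0,B_0)$ carrying $[1]$ to $[1]$ is the class of a unital nuclear embedding. Two unital nuclear embeddings with the same class are approximately unitarily equivalent.
\end{itemize}
The first is \cite[Proposition 6.3.3]{Ro} together with Arveson's extension theorem; to reduce to unital $V$, add a small multiple of a state and normalize. The second is \cite[Theorems A and B, and \S9]{Ga}. It is stated there for $KK_{\rm nuc}$, which agrees with $KK$ in this situation by \cite{Sk}. Both facts apply to $B_\omega$ and to its nonzero corners.

Fix a faithful normal state $\psi$ on $M$ and put $\|x\|_\#^2=\psi(x^*x+xx^*)$. Let
\[ J_M=\{(x_n)\in M_\omega:\lim\nolimits_\omega\|x_n\|_\#=0\},\qquad J=J_M\cap B_\omega. \]
These are hereditary subalgebras of $M_\omega$ and $B_\omega$, and $J_M$ is an ideal in $M+J_M$. Also $J\ne0$, since $B$ contains an infinite orthogonal sequence of nonzero projections. A quasicentral approximate unit and a diagonal argument give the following.
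\begin{itemize}
\item[($*$)] For each separable $C^*$-algebra $F\subseteq M+J_M$ there is a positive contraction $e\in J_M\cap F'$ that acts as a unit on $F\cap J_M$. If $F\subseteq B_\omega$, we can take $e\in J$.
\end{itemize}
We define $d(\ba,\bb)$ for $\bb$ in $M_\omega$ by taking the limit along $\omega$.

A tuple $\bb$ in $B$ is an \emph{$(\ba,\delta)$-lift} if $\|b_i-a_i\|_\#<\delta$ for all $i$ and there is a contraction $y\in M$ with
\[ \|y-1\|_\#<\delta,\qquad d(\ba,\bb-y^*\ba y)<\delta. \]
A bounded $*$-linear map $\Phi:A\to B_\omega$ is a \emph{lift} if, for every tuple $\ba$ in $A$ and every $\delta>0$, almost all terms of a sequence representing $\Phi(\ba)$ are $(\ba,\delta)$-lifts. Equivalently, $\Phi(a)-a\in J_M$ for all $a$, and for each $\ba$ there is a contraction $y\in1+J_M$ with $d(\ba,\Phi(\ba)-y^*\ba y)=0$. It suffices to test tuples from a dense subset of the self-adjoint part of $A$ that contains $1$, because a small change in $\ba$ can be compensated by a small multiple of $1\otimes1$.

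\begin{claim}
If $\Phi$ is a lift and $x\in J$, then $x^*\Phi(\cdot)x:A\to B_\omega$ is nuclear and c.p.
\end{claim}

\begin{proof}
We first show that for tuples $\ba$ in $A$ and $\bb$ in $B$, the distance from $\bb$ to the convex cone
\[ \{\beta(\ba):\ \beta:A\to B\text{ factorable}\} \]
is at most $d(\ba,\bb)$. Suppose the distance exceeds $\eps$. The Hahn--Banach theorem gives self-adjoint $f_i\in B^*$ with $\sum\|f_i\|=1$ and $\sum f_i(b_i)<-\eps$, and with $\sum f_i(\beta(a_i))\ge0$ for all factorable $\beta$. Let $(\pi,\xi)$ be the GNS representation of $\sum|f_i|$. Then $f_i=\langle\xi,\pi(\cdot)c_i\xi\rangle$ for self-adjoint contractions $c_i\in\pi(B)'$. The maps
\[ \beta(a)=\sum_{j,l}\langle\eta_j,a\eta_l\rangle\,t_j^*t_l,\qquad \eta_j\in L^2(M),\ t_j\in B, \]
are factorable, and testing on them shows that $\sum a_i\otimes c_i\ge0$.

Split $\pi$ into a subrepresentation of $L^2(M)$ and a part disjoint from $L^2(M)$. On the first part, $\sum\pi(b_i)c_i\ge-d(\ba,\bb)$ by definition. Since $M'$ contains unital copies of all matrix algebras, compressing the $c_i$ to finite dimensional subspaces shows that $\sum b_i\otimes c_i\ge-d(\ba,\bb)$. By (T1) for $B$, the same bound therefore holds on the second part. Hence $\eps<d(\ba,\bb)$, as asserted.

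Now let $\ba$ contain $1$, and take $y$ as in the definition of a lift. Since $yx\in J_M$, (T2) for $A$ and subadditivity give $d(\ba,x^*\Phi(\ba)x)=0$. So $x^*\Phi(\cdot)x$ agrees on $\ba$ with a map represented by a bounded sequence of factorable maps. Such a map extends to a c.p.\ map on $B(L^2(M))$, and its restriction to $A$ is nuclear because $A$ is exact. Thus $x^*\Phi(\cdot)x$ is a pointwise limit of nuclear c.p.\ maps.
\end{proof}

\begin{claim}
There is a lift.
\end{claim}

\begin{proof}
Let $\ba$ be a tuple in $A$ containing $1$, with span $\mathcal S$, and let $\delta>0$. It is enough to find a c.p.\ contraction $\mathcal S\to B$ taking $\ba$ to an $(\ba,\delta)$-lift.

The exact algebra $B$ is locally reflexive \cite[Chapter 9]{BO}, and $M$ is a direct summand of $B^{**}$. So there are c.p.\ contractions $\beta:\mathcal S\to B$ for which all $\|\beta(a_i)-a_i\|_\#$ are as small as we like. Choose such a $\beta$, and a spectral projection $f\in M$ of $\sum(\beta(a_i)-a_i)^2$, so that the numbers
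\[ \|\beta(a_i)-a_i\|_\#,\qquad\|1-f\|_\#,\qquad\sum\|f(\beta(a_i)-a_i)f\| \]
are much smaller than $\delta$ and also $\|f\beta(a_i)f-a_i\|_\#<\delta$. Take positive contractions $g_n\in B$ converging strongly to $f$, and put $g=(g_n)\in f+J_M$. By ($*$) there is a positive contraction $e\in J_M$ commuting with $f$, $g$ and $\beta(\ba)$, such that $(1-e)(g-f)=0$. With $x=ge^{1/2}$ and $y=f(1-e)^{1/2}$ we have
\[ g\beta(\ba)g=x^*\beta(\ba)x+y^*\beta(\ba)y. \]
Since $x\in J_M$, (T2) for $B$ and \eqref{mono} give $d(\ba,x^*\beta(\ba)x)=0$. The second term is close in norm to $y^*\ba y$. Hence $g_n\beta(\cdot)g_n$ is the required map for almost all $n$.
\end{proof}

\begin{claim}
Let $\Phi$ be a lift and let $X\subseteq J$ be countable. There is a projection $p\in J$ that commutes with $\Phi(A)$ and acts as a unit on $X$, such that $(1-p)\Phi$ is a $*$-homomorphism taking $1$ to $1-p$.
\end{claim}

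\begin{proof}
Let $F=C^*(1,\Phi(A),X)$ and $I=F\cap J$. The quotient map $M+J_M\to M$ restricts to a surjection $\chi:F\to A$ with kernel $I$, and $\chi\Phi=\id$. We need a projection in $J\cap F'$ that is a unit for $I$. Put
\[ J_0=\{x\in J\cap F':xI=0\}. \]
This is an ideal in $J\cap F'$, and $xy=x\Phi(\chi(y))$ for $x\in J_0$ and $y\in F$.

Following Kirchberg's argument for relative commutants, we show that $J_0$ is zero or purely infinite and simple. Let $f,g\in J_0$ be positive, with $\|f\|=1$. The element $f$ is central in $F_1=C^*(F,f)$. The quotient of $F_1$ by the ideal generated by $1-f$ is a nonzero quotient of the simple algebra $A$. So $\chi$ extends to a $*$-homomorphism on $F_1$ with $\chi(f)=1$. By Claim~1, the map $y\mapsto g\Phi(\chi(y))$ is nuclear on $F_1$. Apply (K1) to the direct sum of two copies of it, placed in $B_\omega$ by two isometries with orthogonal ranges. We obtain $x_1,x_2\in B_\omega$ with
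\[ x_i^*yx_j=\delta_{ij}\,g\Phi(\chi(y)),\qquad y\in F_1. \]
Then $x_i^*x_i=g$ and $fx_i=x_i$, so $x_i\in J$ and $x_iI=0$. For $y\in F$ we have $x_i^*yx_i=gy$, and expanding gives $(yx_i-x_iy)^*(yx_i-x_iy)=0$. Thus $x_i\in J_0$ and $x_i^*fx_j=\delta_{ij}g$, which proves the assertion.

Take $e\in J\cap F'$ as in ($*$). Then $e-e^2\in J_0$, and any projection in $e+J_0$ will do. We may assume that $J_0\neq0$. It has real rank zero \cite{Zh}. By \cite[3.14 and 3.15]{BP}, such a projection therefore exists provided that $u=\exp(2\pi ie)$ is trivial in $K_1(J_0)$.

Every unitary $v\in1+J_0$ defines a $*$-homomorphism
\[ \pi_v:C_0(\T\setminus\{1\})\otimes A\to B_\omega,\qquad g\otimes a\mapsto g(v)\Phi(a), \]
and homotopic unitaries give homotopic maps. The map $\pi_u$ is null-homotopic, since it extends to the cone $C_0[0,1)\otimes A$ by $g\otimes a\mapsto g(e)\Phi(a)$. By real rank zero, $u$ is homotopic to $v+1-q$, where $q\in J_0$ is a nonzero projection and $v$ is a unitary of $qJ_0q$. If $v$ does not have full spectrum, we are done. Otherwise let $v'=\exp(2\pi ib)$, where $b\in qJ_0q$ is self-adjoint with spectrum $[0,1]$. The formulas
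\[ g\otimes a\mapsto g(v)\Phi(a),\qquad g\otimes a\mapsto g(v')\Phi(a) \]
define unital $*$-homomorphisms $C(\T)\otimes A\to qB_\omega q$. They are injective because $A$ is simple. They are nuclear by Claim~1 and a partition of unity on $\T$. They agree on $1\otimes A$, and both have $KK$-class zero on $C_0(\T\setminus\{1\})\otimes A$. By (K2) they are conjugate by a unitary of $qB_\omega q$. That unitary commutes with $q\Phi(A)$ and so lies in $qJ_0q$. Hence $[u]=[v]=[v']=0$.
\end{proof}

\begin{claim}
There is a unital $*$-homomorphism $A\to B_\omega$ that is a lift and has class $\iota_*\kappa$. Any two unital $*$-homomorphisms that are lifts and have the same class in $KK(A,B_\omega)$ are unitarily equivalent.
\end{claim}

\begin{proof}
Take $\Phi$ from Claim~2 and a nonzero $p$ from Claim~3. By (K2) there is a unital nuclear embedding $\nu:A\to pB_\omega p$ with class $\iota_*\kappa-[(1-p)\Phi]$. As $d(\ba,\nu(\ba))=0$ for all $\ba$, the $*$-homomorphism $(1-p)\Phi+\nu$ is a lift, with $y(1-p)$ in place of $y$.

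Let $\Phi_1,\Phi_2$ be as in the second assertion. Apply Claim~3 to $\Phi_1$ and a countable dense subset of $(\Phi_1-\Phi_2)(A)\subseteq J$. The resulting $p$ commutes with both maps, and $(1-p)\Phi_1=(1-p)\Phi_2$. The maps $p\Phi_1$ and $p\Phi_2$ are nuclear by Claim~1 and have the same class. By (K2) they are conjugate in $pB_\omega p$.
\end{proof}

Let $\omega$ be a free ultrafilter on $\N$, and represent the $*$-homomorphism $\Phi$ of Claim~4 by maps $\Phi_n:A\to B$. The families $(\Phi_m)_{m,n}$ and $(\Phi_n)_{m,n}$ define two lifts into $B_{\omega\otimes\omega}$, both of class $\iota_*\kappa$, so they are unitarily equivalent. Thus, given a finite set and a tolerance, for almost every $m$ the map $\Phi_m$ is close on that set to a unitary conjugate of $\Phi_n$ for almost every $n$.

Choose successively $m_1,m_2,\dots$ with this property, for increasing finite sets with dense union and summable tolerances. Arrange that $m_{k+1}$ is one of the good values of $n$ for $m_k$, and that the $\Phi_{m_k}$ form an asymptotic $*$-homomorphism. Suitable conjugates of the $\Phi_{m_k}$ then converge to a unital $*$-homomorphism $\alpha:A\to B$, and $\iota\alpha$ is unitarily equivalent to $\Phi$. So $[\iota\alpha]=\iota_*\kappa$, and for all $\ba$ and $\delta$ some unitary conjugate of $\alpha$ takes $\ba$ to an $(\ba,\delta)$-lift. In the same way we obtain $\beta:B\to A$ from $\kappa^{-1}$.

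Let $\alpha'$ be a conjugate of $\alpha$ for which $\bb=\alpha'(\ba)$ is an $(\ba,\delta)$-lift, with contraction $y$. Let $\beta'$ be a conjugate of $\beta$ for which $\beta'(\bb)$ is a $(\bb,\delta')$-lift in $A$, with contraction $y'$. We have
\[ \beta'(\bb)-(yy')^*\ba(yy')=\big(\beta'(\bb)-y'^*\bb y'\big)+y'^*(\bb-y^*\ba y)y'. \]
By \eqref{mono}, $\beta'\alpha'(\ba)$ is an $(\ba,2\delta)$-lift in $A$ once $\delta'$ is small enough. Hence a unitary conjugate of $\iota\beta\alpha:A\to A_\omega$ is a lift. Writing $\beta_\omega:B_\omega\to A_\omega$ for the induced map, its class is
\[ (\beta_\omega)_*\iota_*\kappa=\kappa\cdot[\iota\beta]=[\iota]. \]
The map $\iota:A\to A_\omega$ is itself a lift, with $y=1$. By Claim~4, applied with $B=A$, the endomorphism $\beta\alpha$ is approximately inner. The same holds for $\alpha\beta$. Elliott's intertwining argument \cite[\S2.3]{Ro} gives an isomorphism approximately unitarily equivalent to $\alpha$. It induces $\kappa_*$, because $K_*(B)\to K_*(B_\omega)$ is injective.
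\end{proof}

\begin{proof}[Proof of Theorem 1]
We show that the free product with $D''$ does not depend on the state chosen on the other factor, and deduce (i) by intertwining. This places $B_1$ and $B_2$ in the same factor. We then prove that they are tight and apply Theorem~2.

Let $C$ be unital, separable and nuclear, with a separating state $\phi$. Put
\[ B=(C,\phi)*(D,\varphi),\qquad P=\pi_\phi(C)'',\qquad M=(P,\phi)*(D'',\varphi). \]
Then $P$ is injective and $B$ is weakly dense in $M$. Let $\mathcal T$ be the Toeplitz--Pimsner algebra of the $C$-correspondence $X=L^2(C,\phi)\otimes\mathcal K\otimes C$, acting on the Fock module $\mathcal F(X)$. It is generated by $C$ and operators $\ell(\xi)$, $\xi\in\mathcal K$, with $\ell(\xi)^*x\ell(\eta)=\phi(x)\langle\xi,\eta\rangle$ for $x\in C$. The subalgebra generated by $C$ and the $w(h,j)$ is $B$, and $L^2(M)=\mathcal F(X)\otimes_CL^2(C,\phi)$; see \cite{Sh2} and \cite[Chapter 4]{BO}.

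\begin{claim}
$B$ is exact, purely infinite and simple, and the inclusion $C\to B$ is a $KK$-equivalence.
\end{claim}

\begin{proof}
Since $\mathcal T$ is nuclear \cite[Theorem 4.6.25]{BO}, $B$ is exact. Each free copy of $D$ contains a semicircular element, and hence a unitary of state zero. So $B$ is a nontracial free product, with respect to faithful states, of infinitely many algebras containing such unitaries. By \cite[Theorem 2.1]{DR2}, it is purely infinite and simple.

The argument for $KK$-theory is in the spirit of Germain \cite{Ge}. Let $D_1$ be another copy of $D$, with generators $w_1(h,j)$ and correspondence $X_1$. Define $\alpha_t:B\to B*D_1$ to be the identity on $C$, with
\[ \alpha_t(w(h,j))=\cos t\;w(h,j)+\sin t\;w_1(h,j). \]
The Hilbert $B$-module of the expectation $B*D_1\to B$ is $(C\oplus\mathcal E)\otimes_CB$, where $\mathcal E=\mathcal F(X\oplus X_1)\otimes_CX_1$. Let $\pi$ be the left action of $B*D_1$ on this module. Let $\pi'$ be the Fock action on $\mathcal E\otimes_CB$, extended by zero. On generators, $\pi-\pi'$ has finite rank, so $(\pi\alpha_t,\pi'\alpha_t)$ is a homotopy of Cuntz pairs.

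At $t=0$ we have $\pi|_B=\id_B\oplus\pi'|_B$, so the class is $1_B$. At $t=\pi/2$ both representations come from representations on $C\oplus\mathcal E$. These define $\gamma\in KK(B,C)$ whose image in $KK(B,B)$ is $1_B$. The restriction of $\gamma$ to $C$ is $1_C$, so $\gamma$ is inverse to the inclusion.
\end{proof}

We next recall a construction from \cite{Sh3}. For a semifinite von Neumann algebra $(\mathcal N,\Tr)$, let $\mathcal N^\sharp$ be generated by $\mathcal N$ and an $\mathcal N$-valued circular family $z_j(x\otimes y)$. Here $j\in\N$ and $x,y\in\mathcal N\cap L^2(\mathcal N)$, and for $b\in\mathcal N$ the covariances are
\begin{align*}
E\big(z_j(x\otimes y)^*\,b\,z_l(x'\otimes y')\big)&=\delta_{jl}\Tr(x^*bx')\,y^*y',\\
E\big(z_j(x\otimes y)\,b\,z_l(x'\otimes y')^*\big)&=\delta_{jl}\Tr(yby'^*)\,xx'^*.
\end{align*}
The expectation $E:\mathcal N^\sharp\to\mathcal N$ is faithful, and $\Tr\circ E$ is a trace, again denoted by $\Tr$. Each $z_j$ extends to an $L^2$-isometric bimodule map on the left and right bounded vectors of $L^2(\mathcal N)\otimes L^2(\mathcal N)$.

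For any von Neumann algebra $N$, let $\widetilde N$ be its continuous core, with trace $\Tr$ and dual action $\theta$ \cite{Ta}. A faithful normal state $\psi$ gives a self-adjoint operator $H_\psi$ affiliated with $\widetilde N$, such that $e^{itH_\psi}$ implements $\sigma^\psi_t$ and
\begin{equation}\label{trace}
\theta_t(H_\psi)=H_\psi-t,\qquad\Tr\big(xf(H_\psi)\big)=\psi(x)\int f(s)e^{-s}\,ds\quad(x\in N).
\end{equation}
For a bounded Borel function $K$ of compact support on $\R^2$, let $z_j^\psi(K)\in\widetilde N^\sharp$ be the value of $z_j$ on the vector $K(H_\psi\otimes1,1\otimes H_\psi)$. The covariances give
\begin{equation}\label{norm}
\|z_j^\psi(K)\|\le\sup_t\Big(\int|K(s,t)|^2e^{-s}ds\Big)^{1/2}+\sup_s\Big(\int|K(s,t)|^2e^{-t}dt\Big)^{1/2}.
\end{equation}
For $K_h(s,t)=e^{s/2}h(s-t)$ the right side is finite. So we can define $w_\psi(h,j)$ as the strong limit of $z_j^\psi(K_h1_{[-n,n]^2})$.

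\begin{claim}
There is an isomorphism from the core of $(N,\psi)*(D'',\varphi)$ onto $\widetilde N^\sharp$ that fixes $\widetilde N$, preserves the expectations onto $\widetilde N$, and takes $w(h,j)$ to $w_\psi(h,j)$. The image of $(N,\psi)*(D'',\varphi)$ does not depend on $\psi$. If $\|\psi_k-\psi\|\to0$, then $w_{\psi_k}(h,j)\to w_\psi(h,j)$ $*$-strongly.
\end{claim}

\begin{proof}
We use Shlyakhtenko's description of the core; compare also \cite{KW}. Write $H=H_\psi$. The core of the free product is the free product of the cores, amalgamated over $W^*(H)$, and the $w(h,j)$ form a circular family over $\widetilde N$ \cite{Sh2}, \cite{Sh3}. For $b=xf(H)$ with $x\in N$, the formula for the modular group of $D''$ gives
\begin{align*}
E\big(w(h,j)^*\,b\,w(h',l)\big)&=\delta_{jl}\,\psi(x)\int\overline{h(a)}h'(a)f(H+a)\,da,\\
E\big(w(h,j)\,b\,w(h',l)^*\big)&=\delta_{jl}\,\psi(x)\int e^ah(a)\overline{h'(a)}f(H-a)\,da.
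\end{align*}
By \eqref{trace}, the $w_\psi(h,j)$ have the same covariances. A circular family is determined by its covariances, so we obtain an embedding. It is onto because the truncated kernels $K_h$ generate $L^2(\widetilde N)\otimes L^2(\widetilde N)$ as a bimodule.

The action $\theta$ extends to $\widetilde N^\sharp$ by
\[ \theta_t\big(z_j(x\otimes y)\big)=e^{t/2}z_j\big(\theta_t(x)\otimes\theta_t(y)\big). \]
This extension does not involve $\psi$ and fixes every $w_\psi(h,j)$. It is therefore the dual action, and the image of the free product is its fixed point algebra.

If $\psi_k\to\psi$, the Connes cocycles converge strongly to $1$. So $g(H_{\psi_k})\to g(H_\psi)$ strongly for $g\in C_c(\R)$, and also in $L^2(\Tr)$, since the $L^2$-norms are equal. Approximating continuous kernels by sums of products, we get
\[ w_{\psi_k}(h,j)g(H_{\psi_k})\to w_\psi(h,j)g(H_\psi)\quad\text{in }L^2(\Tr), \]
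and likewise for the adjoints. The operators are uniformly bounded, so they converge $*$-strongly.
\end{proof}

\begin{claim}
Part (i) of the theorem holds.
\end{claim}

\begin{proof}
Here $P$ is any injective algebra. Let $Q_1,Q_2,\dots$ be copies of $(D'',\varphi)$. We show that
\[ M_0=Q_1*Q_2*\cdots\qquad\text{and}\qquad M=(P,\phi)*Q_1*Q_2*\cdots \]
are isomorphic. We use a one-sided intertwining by automorphisms, as in \cite{HP}, \cite{OAI} and \cite{Sh4}. Fix $n$ and let $N=(P,\phi)*Q_n$, which is a factor of type III$_1$ by \cite{Ue}.

By the classification of injective algebras, $P$ is the algebra of a hyperfinite nonsingular equivalence relation (see \cite{Ta}). So it is generated by an increasing sequence of finite type I subalgebras, with expectations preserving a common faithful normal state. Apply martingale convergence, first to this sequence and then inside each of its terms. We obtain finite dimensional unital subalgebras $P_k\subseteq P$ and faithful normal expectations $E_k:P\to P_k$ such that $\|\phi E_k-\phi\|\to0$ and $E_k(x)\to x$ $*$-strongly for all $x\in P$.

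By the Connes--St\o rmer theorem \cite{CS}, any two faithful normal states of a III$_1$ factor are approximately unitarily conjugate in norm. So there are a unital embedding $\jmath:P_k\to Q_n$ and a faithful normal expectation $E':Q_n\to\jmath(P_k)$ with $\|\phi\jmath^{-1}E'-\varphi|_{Q_n}\|<1/k$. Some unitary of $N$ implements $\jmath$. A faithful normal expectation of $N$ onto $P_k$ amounts to a faithful normal state on each summand of $P_k'\cap N$, and these summands are III$_1$ factors. By \cite{CS} again, we may correct the unitary by an element of $P_k'\cap N$, so that it carries $\phi E_kE_P$ to within $1/k$ of $\phi\jmath^{-1}E'E_{Q_n}$. Here $E_P$ and $E_{Q_n}$ are the $\varphi$-preserving expectations. We have found unitaries $u_k\in N$ with
\[ u_kP_ku_k^*\subseteq Q_n,\qquad\|\varphi\circ\Ad u_k-\varphi\|\to0\ \text{ on }N. \]

Now $M$ is the free product of $N$ with $\ast_{j\ne n}Q_j\cong D''$. By Claim~6, $\Ad u_k$ extends to an automorphism $\beta_k$ of $M$ that takes the generators $w_\varphi$ of $\ast_{j\neq n}Q_j$ to the corresponding $w_{\varphi\circ\Ad u_k^*}$. Thus $\|\varphi\beta_k-\varphi\|\to0$, and $\beta_k(w)\to w$ $*$-strongly for each of these generators. The $\beta_k$ therefore define a $*$-homomorphism from $M$ into its Ocneanu ultrapower. This map fixes the generators just mentioned and carries $P$ into the ultrapower of $M_0$.

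Let $U_\beta$ denote the standard implementation of an automorphism $\beta$. Taking $n$ and then $k$ large, we conclude the following. Given finite sets $Y_0\subseteq L^2(M_0)$ and $Y\subseteq L^2(M)$, and $\eps>0$, there is an automorphism $\beta$ of $M$ with
\[ \|U_\beta\xi-\xi\|<\eps\quad(\xi\in Y_0),\qquad\operatorname{dist}(U_\beta\zeta,L^2(M_0))<\eps\quad(\zeta\in Y). \]

Take dense sequences $\xi_i$ in $L^2(M_0)$ and $\zeta_i$ in $L^2(M)$. Choose automorphisms $\gamma_1,\gamma_2,\dots$ inductively, and put $W_m=U_{\gamma_1}^*\cdots U_{\gamma_m}^*$. For $i\le m$ we require $W_m^*\zeta_i$ to be within $2^{-m}$ of some $\xi_{m,i}\in L^2(M_0)$. We also require $U_{\gamma_m}$ to move $\xi_1,\dots,\xi_m$, and all $\xi_{l,i}$ with $l<m$, by less than $2^{-m}$. Then $W_m$ converges strongly on $L^2(M_0)$ to an isometry $W$. It is onto, since $\|W\xi_{m,i}-\zeta_i\|\le2^{1-m}$. For $x\in M_0$ the elements $W_mxW_m^*$ of $M$ converge strongly to $WxW^*$, so $WM_0W^*\subseteq M$. As $W$ intertwines the modular conjugations, the same inclusion holds for the commutants. Hence $WM_0W^*=M$.
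\end{proof}

In particular, $M$ is a type III factor. It remains to prove that $B$ is tight in $M$. We begin with a tracial estimate.

\begin{claim}
Let $\mathsf p_1,\dots,\mathsf p_m$ be self-adjoint $*$-polynomials of degree at most two, and let $\Lambda\ge1$ and $0<\eps<1$. There is $\delta>0$ with the following property.

Let $(\mathcal Q,\tau)$ be the free product of the hyperfinite II$_1$ factor $\mathcal R$ with the algebra of a countable free family of standard circular elements $z_j$. Let $f_\alpha\in\mathcal R$ be $2^{k_0}$ equivalent projections with sum $1$, and let $e$ be a sum of some of them. Suppose that
\[ x_l=\sum_{\alpha,\beta}K_l(\alpha,\beta)f_\alpha z_{j_l}f_\beta,\qquad\|x_l\|\le\Lambda,\qquad|K_l|\le\varkappa, \]
and that $a_i=r_i+e\,\mathsf p_i(x)\,e$, where $r_i\in\mathcal R$ is self-adjoint and $\|r_i\|\le\Lambda$. Let $q\in\mathcal Q$ be a nonzero projection with $\varkappa^2\tau(q)\le\delta$. Let $c_i\in q\mathcal Qq$ be self-adjoint contractions with $\sum a_i\otimes c_i^{\op}\ge-\eps$. Then
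\[ \sum\tau(\eta^*a_i\eta c_i)\ge-5\eps\,\tau(q) \]
for every contraction $\eta\in\mathcal Qq$.
\end{claim}

\begin{proof}
Write $\mathcal R$ as the closure of an increasing union of matrix algebras $M_n$, with $n$ a power of $2$, that eventually contain the $f_\alpha$. For large $n_0$, the expectation onto $W^*(M_{n_0},z_1,z_2,\dots)$ fixes $e$ and the $x_l$ and maps $\mathcal R$ onto $M_{n_0}$. Applying it to the $a_i$ preserves the hypotheses and changes the conclusion arbitrarily little. So we may assume that $r_i\in M_{n_0}$.

Let $Z_j$ be independent $n\times n$ matrices with independent complex Gaussian entries of variance $1/n$. Let $X_l$ and $A_i$ be obtained from $x_l$ and $a_i$ by substituting $Z_j$ for $z_j$. Put $k=\lceil\tau(q)n\rceil$. Call a tuple $\bC$ of $k\times k$ contractions \emph{admissible} if $\sum a_i\otimes C_i^t\ge-2\eps$, and for such a tuple set
\[ F_{\bC}(Z)=\frac1k\inf\Big\{\sum\Tr(Y^*A_iYC_i):\ Y\in M_{n,k},\ \|Y\|\le1\Big\}. \]

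We use the following theorem of Chen, Garza-Vargas and van Handel \cite[Theorem 1.1]{CGH}. Fix a degree, a number of independent GUE matrices of size $N$, and $t\in(0,1]$. There is $c>0$ such that, for every polynomial of that degree with matrix coefficients of size at most $e^{cN}$, its norm on the GUE matrices exceeds $1+t$ times its norm on free semicircular elements with probability at most $c^{-1}Ne^{-cN}$.

The matrix $\sum A_i\otimes C_i^t$ is such a polynomial, with $N=n/n_0$ and coefficients in $M_{n_0}\otimes M_k$. Its free counterpart is $\sum a_i\otimes C_i^t$. Applying the theorem to a large constant minus this polynomial, we see that $F_{\bC}\ge-3\eps$ with probability tending to $1$, uniformly in admissible $\bC$. Also, the event $\mathcal G$ that all $\|X_l\|\le\Lambda+1$ almost surely holds for all large $n$.

Below, $L_1,L_2,L_3$ depend only on the $\mathsf p_i$, $\Lambda$ and $\eps$. Each $X_l$ is a Schur product of $Z_{j_l}$ with a matrix whose entries are bounded by $\varkappa$, and $\|YC_iY^*\|_{\rm HS}\le\sqrt k$. So on $\mathcal G$ the function $F_{\bC}$ is Lipschitz for the Hilbert--Schmidt norm, with constant $L_1\varkappa/\sqrt k$. Extend it from $\mathcal G$ with the same constant and use Gaussian concentration about the median. For large $n$ this gives
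\[ \mathbf P\big(\mathcal G\cap\{F_{\bC}<-4\eps\}\big)\le\exp\Big(-\frac{nk}{L_2\varkappa^2}\Big)\le\exp\Big(-\frac{k^2}{2L_2\delta}\Big). \]
On the other hand, there is a set of at most $\exp(L_3k^2)$ admissible tuples such that, on $\mathcal G$, every $F_{\bC}$ is within $\eps$ of one of the corresponding functions. Take $\delta=(4L_2L_3)^{-1}$. By the Borel--Cantelli lemma, almost surely for all large $n$,
\begin{equation}\label{all}
F_{\bC}(Z)\ge-5\eps\quad\text{for every admissible }\bC.
\end{equation}

By almost sure asymptotic freeness \cite[\S5.4]{AGZ}, we can fix a sample satisfying \eqref{all} for which $z_j\mapsto(Z_j)$ gives a trace-preserving embedding of $\mathcal Q$ in the tracial ultraproduct of the $M_n$. Lift $q$ to projections $q_n$ of rank $k$, lift $\eta$ to contractions in $M_nq_n$, and lift the $c_i$ to self-adjoint contractions $\tilde c_i\in\prod q_nM_nq_n$. Let $\mathcal I$ be the ideal of tracially null sequences in this product.

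The algebra $\mathcal A=C^*(M_{n_0},z_1,z_2,\dots)$ is exact. So the negative part of $\eps+\sum a_i\otimes\tilde c_i^{\,\op}$ belongs to $\mathcal A\otimes\mathcal I^{\op}$. Replace $\tilde c_i$ by $(1-u)\tilde c_i(1-u)$, where $u$ is a late member of an approximate unit of $\mathcal I$. These are still lifts, and now every coordinate is admissible. Applying \eqref{all} and passing to the limit gives the conclusion.
\end{proof}

\begin{claim}
$B\subseteq M$ satisfies (T2).
\end{claim}

\begin{proof}
Let $\mathcal S\subseteq B$ be the sum of $C$ and the space of $*$-polynomials of degree at most two in the $w(h,j)$. We first treat a tuple $\ba=(a_1,\dots,a_m)$ in $\mathcal S$. Write $a_i=r_i+\mathsf p_i(w)$, with $r_i\in C$, where $w$ stands for finitely many generators $w(h_l,j_l)$. Choose $r\ge1$ so that each $h_l$ is supported in $[-r,r]$ and bounded by $r$. Choose $\Lambda$ larger than $1$ plus the norm of any of the $a_i$, $r_i$ and $w(h_l,j_l)$.

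Fix $0<\eps<1$. Let $c_i\in M$ be self-adjoint contractions with $\sum a_i\otimes c_i^{\op}\ge0$. Let $p\in M$ be a projection and $\xi\in pL^2(M)$ a unit vector. We show that
\begin{equation}\label{goal}
\sum\langle\xi,a_i\xi c_i\rangle\ge-8\eps
\end{equation}
if $\varphi(p)$ is smaller than a constant depending only on $\ba$ and $\eps$. This gives (T2) for $\ba$, since a sequence $x_n$ as in (T2) is asymptotically equal in norm to $p_nx_n$, for projections $p_n$ with $\varphi(p_n)\to0$.

We begin by replacing $\xi$ by a bounded element of the core. Write $\xi=v\rho^{1/2}$ for its polar decomposition, and let $H_\rho$ be the operator \eqref{trace} for the state $\rho$, defined on the support $v^*v$. For $T\ge1$ put
\[ q=1_{[0,T]}(H_\rho),\qquad\eta=T^{-1/2}\,v\,e^{H_\rho/2}q. \]
Then $\eta=p\eta q$, $\|\eta\|_2=1$, $\|\eta\|^2\le e^T$ and $\Tr(q)\le1$. For $a,c\in M$, let $\mu$ be the complex measure with
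\[ \int e^{itu}d\mu(u)=\rho\big(v^*av\,\sigma_t^\rho(v^*vcv^*v)\big). \]
The spectral theorem for the modular operator shows that $\int(1+e^u)\,d|\mu|\le2\|a\|\|c\|$, and together with \eqref{trace} it gives
\[ \langle\xi,a\xi c\rangle=\int e^{u/2}d\mu(u),\qquad\Tr(\eta^*a\eta c)=\int e^{u/2}\big(1-|u|/T\big)_+d\mu(u). \]
Since $|u|e^{u/2}\le1+e^u$, these numbers differ by at most $2\|a\|\|c\|/T$. Take $T=2m\Lambda/\eps$. Then the left side of \eqref{goal} is within $\eps$ of $\sum\Tr(\eta^*a_i\eta c_i)$.

Let $\delta$ be given by Claim~8 for the $\mathsf p_i$, $\Lambda$ and $\eps e^{-T}$. Choose $s_1\ge0$ with $r^2e^{r+1-s_1}\le\delta$. With $H=H_\varphi$, formula \eqref{trace} gives
\[ \|1_{(-s_1,\infty)}(H)\eta\|_2^2\le e^T\Tr\big(p\,1_{(-s_1,\infty)}(H)\big)=e^{T+s_1}\varphi(p). \]
So if $\varphi(p)$ is small enough, there is $s_2>s_1$ such that the part of $\eta$ outside the spectral interval $[-s_2,-s_1]$ of $H$ has $L^2$-norm less than $\eps/(2m\Lambda)$.

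Let $f$ be the spectral projection of $H$ for $[-s_2-r-1,\,-s_1+r+1]$; note that $\Tr(f)\ge1$. Divide this interval into $2^{k_0}$ short intervals whose spectral projections $f_\alpha$ have equal trace. Let $e$ be the sum of those $f_\alpha$ whose intervals meet $[-s_2,-s_1]$. Replacing $\eta$ by $e\eta$ changes our sum by less than $\eps$. The generators shift $H$ by at most $r$, so
\[ ea_ie=er_ie+e\,\mathsf p_i(fwf)\,e. \]
Moreover $\sum ea_ie\otimes(qc_iq)^{\op}\ge0$.

By Claim~6, the core of $M$ is $\widetilde P^\sharp$. The injective semifinite algebra $\widetilde P$ has a trace-preserving embedding in the hyperfinite II$_\infty$ factor $\mathcal N$, so $\widetilde P^\sharp\subseteq\mathcal N^\sharp$. Take matrix units $f_{ab}$ in $\mathcal N$ with $f_{11}=f$ and $\sum f_{aa}=1$. The corner $\mathcal Q=f\mathcal N^\sharp f$ is generated by $\mathcal R=f\mathcal Nf$ and the elements $\Tr(f)^{-1/2}z_j(f_{1a}\otimes f_{b1})$. Their covariances show that they are free standard circular elements, free from $\mathcal R$. In particular $\mathcal N^\sharp$ is a factor. Moving $q$ under $f$ by a partial isometry, we may assume that $q$, $qc_iq$ and $e\eta$ lie in $\mathcal Q$.

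The element $fw(h_l,j_l)f$ is given by the restriction of the continuous kernel $K_{h_l}$ to our interval, where $|K_{h_l}|^2\le r^2e^{r+1-s_1}\le\delta$. By \eqref{norm}, for large $k_0$ it is arbitrarily close in norm to an element $x_l$ as in Claim~8, with $\varkappa^2=\delta\Tr(f)$. Then $\varkappa^2\tau(q)=\delta\Tr(q)\le\delta$. Apply Claim~8 to the contraction $e^{-T/2}\,e\eta$, allowing an error $\eps$ for this last approximation. We get
\[ \sum\Tr(\eta^*ea_ie\,\eta c_i)\ge-6\eps, \]
and \eqref{goal} follows.

To pass from $\mathcal S$ to $B$, let $\mathcal H$ be the closed span of $J_ML^2(M)_\omega$ in the Hilbert space ultrapower, with $J_M$ as in the proof of Theorem~2. The algebras $B$ and $\mathcal C=\ell^\infty(\N,M')$ act on $\mathcal H$ and commute. We have shown that the product map is positive on $\mathcal S\odot\mathcal C$, with the order inherited from $B\otimes\mathcal C$. It is completely positive, because finite multiples of the left $M$-module $L^2(M)$ are isomorphic to $L^2(M)$. Extend it to a unital c.p.\ map on $B\otimes\mathcal C$. The multiplicative domain contains $1\otimes\mathcal C$ and $C\otimes1$. It contains each $w(h,j)\otimes1$, since $\mathcal S$ contains the two products of $w(h,j)$ with its adjoint. So the extension is a $*$-homomorphism, and the product map is positive on all of $B\odot\mathcal C$. A failure of (T2) along a subsequence would contradict this.
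\end{proof}

\begin{claim}
$B\subseteq M$ satisfies (T1).
\end{claim}

\begin{proof}
Write $B^{**}=M\oplus M_s$. For a state $\rho$ on $B$, let $\xi_\rho$ be its vector in the positive cone of $L^2(B^{**})$. By \cite{PW} (see also \cite{Ya}), for $a\in B$,
\begin{equation}\label{PW}
\langle\xi_\rho,a\xi_\rho a^*\rangle=\frac1\pi\int_0^\infty\inf_{\substack{y,z\in B\\ y+z=a}}\big(t\rho(y^*y)+\rho(zz^*)\big)\,t^{-3/2}\,dt.
\end{equation}

For $0<r<1$, let $\Theta_r$ be the unital c.p.\ map on $\mathcal T$ that multiplies $\ell(\xi)\ell(\eta)^*$ by $r^{k+l}$ for $\xi\in X^{\otimes k}$ and $\eta\in X^{\otimes l}$. It is the rotation $\alpha_t$ from Claim~5, with $\cos t=r$, followed by compression to $\mathcal F(X)$. It preserves $B$ and tends pointwise to the identity as $r\to1$.

Let $\rho$ be a state on $B$ carried by $M_s$, and put $\rho_r=\rho\Theta_r$. The right side of \eqref{PW} is upper semicontinuous in $\rho$, by dominated convergence. By the Schwarz inequality, its value at $(\rho_r,a)$ is at least its value at $(\rho,\Theta_r(a))$. Polarizing, we obtain
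\begin{equation}\label{conv}
\langle\xi_{\rho_r},a\xi_{\rho_r}b\rangle\to\langle\xi_\rho,a\xi_\rho b\rangle,\qquad a,b\in B.
\end{equation}

Extend $\rho$ to a state on $\mathcal T$. Then $\rho\Theta_r$ has norm at most $r^{2n}$ on the closed span of the $\ell(\xi)\ell(\eta)^*$ with $\xi,\eta\in X^{\otimes n}$. So in the Wold decomposition \cite{MS} of its GNS representation, the fully coisometric part vanishes. The representation is therefore induced, on $\mathcal F(X)\otimes_C\mathcal V$, from a representation of $C$ on a Hilbert space $\mathcal V$.

Write $\mathcal V=\mathcal V_0\oplus\mathcal V_1$, where $\mathcal V_0$ is contained in a multiple of $\pi_\phi$ and $\mathcal V_1$ is disjoint from $\pi_\phi$. The representation of $B$ induced from $\mathcal V_0$ is contained in a multiple of $L^2(M)$. In the representation $\pi$ induced from $\mathcal V_1$, the algebra $C$ acts as a multiple of $\pi_\phi$ on the orthogonal complement of $\mathcal V_1$. So the projection onto $\mathcal V_1$ lies in $\pi(C)''$. Its central support in $\pi(B)''$ is $1$, because $\mathcal V_1$ is cyclic for $B$. It compresses $\pi(B)''$ to the injective algebra generated by $C$ on $\mathcal V_1$, so $\pi(B)''$ is injective. Consequently
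\[ \xi_{\rho_r}=\xi_r'+\xi_r'', \]
where $\xi_r'\in L^2(M)$ and $\xi_r''$ lies in the $L^2$-space of an injective summand of $M_s$.

Let $a_i,b_i\in B$ be self-adjoint, with $\sum a_i\otimes b_i^{\op}\ge0$. By injectivity, $\sum\langle\xi_r'',a_i\xi_r''b_i\rangle\ge0$. For every $\delta>0$, Kaplansky's density theorem in $B^{**}$ gives a positive contraction $x\in B$ with $\varphi(x)<\delta$ and $\rho(x)>1-\delta$. Then $\|x\xi_r'-\xi_r'\|^2<\delta$ for $r$ near $1$. Hence Claim~9 yields
\[ \liminf_{r\to1}\sum\langle\xi_r',a_i\xi_r'b_i\rangle\ge0. \]
By \eqref{conv}, $\sum\langle\xi_\rho,a_i\xi_\rho b_i\rangle\ge0$. The vectors $\xi_\rho$ span $L^2(M_s)$, so the action of $B\odot B^{\op}$ on that space is continuous for the minimal norm. Since $B$ is exact, it has property $C'$ \cite[\S9.2]{BO}, and so the same is true of $B\odot M_s^{\op}$. Passing to multiples and subrepresentations gives (T1).
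\end{proof}

We can now prove (ii). By Claim~5, each $B_k$ is exact, purely infinite, simple and unitally $KK$-equivalent to $C_k$. This shows that the condition in (ii) is necessary. By Claim~7, both $B_1$ and $B_2$ are weakly dense subalgebras of the noninjective factor $D''$, so they are not nuclear. They are tight by Claims~9 and~10. If $C_1$ and $C_2$ are unitally $KK$-equivalent, then so are $B_1$ and $B_2$, and Theorem~2 gives $B_1\cong B_2$.
\end{proof}

\end{document}
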